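\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{pg}[thm]{\!\!}
\def\AA{\mathbb{A}}\def\CC{\mathbb{C}}\def\FF{\mathbb{F}}\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}\def\cH{\mathcal{H}}\def\cL{\mathcal{L}}\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}\def\cU{\mathcal{U}}\def\cV{\mathcal{V}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\PGL}{PGL}\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Nm}{Nm}

\title{Cusp forms of large rank for elliptic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

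\begin{document}

\begin{abstract}
Fix an elliptic curve $X$ over $\FF_q$, an effective divisor $D$ of degree $N\geq2$ and a primitive character modulo $D$. The cusp forms for $\GL_n$ with this conductor and character have $L$-functions of degree $N$, whatever the rank $n$ is. We prove that their zeros equidistribute as $n\to\infty$, with $q$, $X$ and $D$ fixed. The limit is not the Haar measure of $\Un(N)$. Its density is $\prod_{i<j}|\theta(u_i/u_j)|^2$, where $\theta$ is the Jacobi theta function whose nome is a zero of the zeta function of $X$.

More generally, we find the joint limit distribution of all Hecke eigenvalues. We deduce an asymptotic formula for the number of cusp forms, and that almost all of their $L$-functions are non-zero at any given point.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\noindent
By the work of Deligne \cite{De2} and Katz and Sarnak \cite{KS}, the zeros in a family of $L$-functions over $\FF_q$ are distributed like the eigenvalues of a Haar random matrix when $q$ tends to infinity. For fixed $q$, one usually obtains an infinite family by increasing the conductor. Then the number of zeros grows as well, and their joint distribution is the subject of conjectural models such as Sawin's \cite{Sa}. Genus $1$ offers another limit. The $L$-function of a cusp form for $\GL_n$ of conductor $D$ has degree $n(2g-2)+\deg D$. So over an elliptic function field we can fix the field, the conductor and the number of zeros, and let the rank grow.

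The unramified theory of these fields is well understood. Lorscheid \cite{Lo} calculated the Hecke operators for $\PGL_2$ from Atiyah's classification of vector bundles. He obtained the dimension and the support of the space of cusp forms, proved that none of them is toroidal, and described the toroidal forms by the zeros of the zeta function. For higher rank, see the work of Burban and Schiffmann \cite{BS}, Fr\u{a}\c{t}il\u{a} \cite{Fr} and Alvarenga \cite{Al} on the Hall algebra. However, all unramified cusp forms are induced from characters, and in rank at least $2$ their $L$-functions have no zeros. No such description exists in the ramified case.

In this paper we determine the limit of the ramified cuspidal spectrum. Let $X$ be an elliptic curve over $\FF_q$ with Frobenius eigenvalues $\alpha$ and $\bar\alpha$, function field $F$ and adeles $\AA$. Let $\omega$ be a character of $\cO_\AA^\times/\FF_q^\times$ whose conductor $D$ has degree $N\geq2$. Let $\cA_n$ be the finite set of cuspidal representations of $\GL_n(\AA)$ of conductor $D$ whose central character extends $\omega$ and is trivial on a fixed idele of degree $1$. For $\pi\in\cA_n$, we have $L(s,\pi)=\prod_{i=1}^N(1-u_iq^{1/2-s})$ with $|u_i|=1$. We prove in Theorem \ref{main} that, as $n\to\infty$, the unordered tuples $(u_1,\dotsc,u_N)$ equidistribute with density proportional to
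$$ \prod_{i<j}\bigl|\theta(u_i/u_j;\alpha^{-1})\bigr|^2,\qquad\text{where}\quad \theta(u;a)=\prod_{k\geq0}(1-a^ku)(1-a^{k+1}/u). $$
Thus the Weyl denominator in the Haar measure is replaced by the Weyl--Kac denominator, and the zeros of the zeta function of $X$ govern the zeros of the cusp forms. This density is familiar from elliptic hypergeometric integrals \cite{Sp}. The result holds for every $q$, and each cusp form is counted once, without a weight. The theorem also gives the joint distribution for all twists by unramified cusp forms, which amounts to the joint distribution of all Hecke eigenvalues, and it shows that $\#\cA_n$ is asymptotic to a positive multiple of $nq^{nN}$. We do not treat imprimitive $\omega$, and we give no rate of convergence.

The proof starts by weighting each form with the square of its first Whittaker coefficient. We evaluate newforms at bundles with slopes between $0$ and $N$, and Bessel's inequality bounds the weighted spectrum from above by an explicit measure. The Eisenstein series keep a positive share of the weight as $n\to\infty$. We calculate this share, and an identity of unitary matrix integrals then forces equality in the upper bound. Finally, we remove the weights. The Eisenstein contribution has the shape of Nekrasov's partition function \cite{Ne}; a link of this kind between elliptic curves and instantons is known from Schiffmann and Vasserot \cite{SV}. Our proof of the identity begins with Murthy's device \cite{Mu} of averaging the Geronimo--Case--Borodin--Okounkov formula.

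The paper has two parts. Part \ref{part1} calculates the weights. Section \ref{s1} introduces coordinates for Hecke eigenvalues, section \ref{s2} expresses Whittaker coefficients by unipotent bundles, section \ref{s3} contains the matrix integrals and section \ref{s4} describes the weighted spectrum. Part \ref{part2} passes to the limit. Section \ref{s5} proves the upper bound, section \ref{s6} shows that it is attained, and section \ref{s7} contains the main theorem and its consequences.

\part{Whittaker coefficients for elliptic function fields}\label{part1}

\section{Reminder on Hecke eigenvalues}\label{s1}

\noindent
This section fixes notation and encodes the Hecke eigenvalues of a cusp form by a family of unitary matrices. Constants $C$ and implied constants depend only on $X$ and $N$ unless stated otherwise.

\begin{pg}
Put $h_m=\#X(\FF_{q^m})$ and $v_m=h_mq^{-m}=(1-\alpha^{-m})(1-\bar\alpha^{-m})$. Let $\Xi$ be the set of all Frobenius orbits of size $d$ of characters $\xi$ of $X(\FF_{q^d})$, for $d\geq1$. Next to a $\xi\in\Xi$, the letter $d$ always denotes this size. Every character of $X(\FF_{q^m})$ is of the form $\xi\circ\Nm$ with $d\mid m$, so $\sum_{\xi:\,d\mid m}d=h_m$.

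Through the sum map, $\xi$ is a character of the divisor class group of $X\otimes\FF_{q^d}$. It induces an unramified cuspidal representation $\sigma_\xi$ of $\GL_d(\AA)$. The geometric fundamental group of $X$ is abelian, so by \cite{La} the unitary unramified cuspidal representations are the twists $\sigma_\xi\otimes u^{\deg}$ with $|u|=1$ (see also \cite{Fr}). Such a twist is determined by $\xi$ and $u^d$.
\end{pg}

\begin{pg}\label{hecke}
Let $\cH$ be the tensor product, over all places $x$, of copies of the ring of symmetric functions over $\CC$. The power sum $p_i(x)$ has degree $i\deg x$. The products $s_\lambda$ of Schur functions are an orthonormal basis for the Hall inner product. Equivalently, this is the inner product for which the $p_i(x)$ are independent complex Gaussians of variance $i$.

For $y\in X(\FF_{q^m})$ above $x$, put $a_m(y)=p_{m/\deg x}(x)$. For $m=dj$, define
$$ p_j(\xi)=-q^{-m/2}\sum_{y\in X(\FF_{q^m})}\xi(\Nm y)\,a_m(y). $$
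By orthogonality of characters, the $p_j(\xi)$ generate $\cH$ freely, and they are independent Gaussians of variance $jv_{dj}$.

A \emph{parameter} is a homomorphism $z:\cH\to\CC$, written $\Phi\mapsto\Phi(z)$. A generic automorphic representation has a parameter, which evaluates the factor at $x$ on the inverse roots of the local $L$-factor. Put $K_m(z,z')=\sum_{\deg\lambda=m}s_\lambda(z)\overline{s_\lambda(z')}$. Changing the orthogonal basis gives
\begin{equation}\label{kernel}
\sum_{m}K_m(z,z')T^m=\prod_{\xi}\exp\sum_{j\geq1}\frac{p_j(\xi)(z)\,\overline{p_j(\xi)(z')}}{jv_{dj}}\,T^{dj}.
\end{equation}
\end{pg}

\begin{pg}
Let $\cT$ be the compact space of all families $z=(\Theta_\xi)_{\xi\in\Xi}$ of conjugacy classes in $\Un(N)$ such that
\begin{equation}\label{det}
\det\Theta_\xi=\xi(D)\,(\det\Theta_1)^d .
\end{equation}
We regard $z$ as a parameter by $p_j(\xi)(z)=\tr\Theta_\xi^j$, and put $\varepsilon(z)=\det(-\Theta_1)$. The unit circle acts on $\cT$ by $\Theta_\xi\mapsto u^d\Theta_\xi$. The word \emph{invariant} refers to this action.

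Call $\Pi$ \emph{primitive} if it has conductor $D$ and is an isobaric sum of ramified unitary cuspidal representations. By \cite{La} and \cite{De2},
$$ L(s,\Pi\times\sigma_\xi)=\det\bigl(1-q^{d(1/2-s)}\Theta_\xi\bigr) $$
with $\Theta_\xi\in\Un(N)$. The behaviour of $\varepsilon$-factors under unramified twists \cite[5.5]{De1}, applied over $\FF_{q^d}$, gives \eqref{det}. Taking logarithms, we see that $(\Theta_\xi)\in\cT$ is the parameter of $\Pi$.
\end{pg}

\section{Unipotent bundles}\label{s2}

\noindent
Here we write the first Whittaker coefficient as a sum over vector bundles and calculate the effect of Hecke operators on this sum.

\begin{pg}
We use the following facts from \cite{At}. Every bundle on $X$ is a direct sum of semistable ones. If all slopes of $V$ exceed those of $U$, then $\Hom(V,U)=\Ext^1(U,V)=0$. We write $V>0$ if all slopes of $V$ are positive; this includes $V=0$. A bundle is \emph{unipotent} if it is an iterated extension of copies of $\cO$. For unipotent $U$, the sheaf $H^0(U)\otimes\cO$ is a subbundle, and $h^0(U^\vee)=h^0(U)$. Put $(q)_r=\prod_{i=1}^r(1-q^i)$, and define $\Gamma(U)=(q)_{h^0(U)}$ for unipotent $U$ and $\Gamma(U)=0$ otherwise.

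Let $K_0(D)\subset\GL_n(\cO_\AA)$ consist of the matrices with last row $(0,\dotsc,0,*)$ modulo $D$. We give it volume $1$. Let $L_n$ be the Hilbert space of functions on $\GL_n(F)\backslash\GL_n(\AA)$ that transform under $K_0(D)$ by $\omega$ of the last entry. The double cosets classify pairs $(E,\ell)$ of a bundle of rank $n$ and a line $\ell$ in $E|_D$, and $(E,\ell)$ has mass $1/|\Aut(E,\ell)|$. Our convention is $|\det g|=q^{-\deg E}$. We write $L_n^0$ for the corresponding space with $D=0$.

Since $X$ has genus $1$, there is a character $\psi$ of $\AA/F$ with conductor $\cO_\AA$, and $\AA/F$ has volume $1$ if $\cO_\AA$ has. Let $W_\varphi$ be the Whittaker function of $\varphi$ with respect to $\psi$.
\end{pg}

\begin{lemma}\label{gamma}
\begin{enumerate}
\item For a function $\varphi$ on bundles of rank $k$, we have $W_\varphi(1)=(-1)^k\sum_U\Gamma(U)\varphi(U)/|\Aut U|$.
\item We have $\sum_U\Gamma(U)^2\,T^{\rk U}/|\Aut U|=R(T)$, where $R(T)=(1-T)/(1-qT)$.
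\item The numbers $\eta_k=\sum_{\rk U=k}\Gamma(U)^2q^{-h^0(U)}/|\Aut U|$ tend to $1$.
\item The functional $\varphi\mapsto W_\varphi(1)$ on $L_n$ has squared norm $q-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The integral $W_\varphi(1)$ is a sum over bundles $U$ with a full flag and trivialisations of its graded pieces. Let $\gamma(U,s)$ be the sum of the Whittaker character over those flags that begin with the section $s\neq0$. Let $\partial:H^0(U/s)\to H^1(\cO)=\FF_q$ be the boundary map. Then
$$ \gamma(U,s)=\sum_{t\neq0}\psi_0(\partial t)\,\gamma(U/s,t) $$
for a non-trivial character $\psi_0$ of $\FF_q$. We have $h^0(U)=h^0(U/s)+1$ if $\partial=0$, and $h^0(U)=h^0(U/s)$ otherwise. By induction, $\gamma(U,s)=(-1)^{k-1}(q)_{h^0(U)-1}$. Summing over $s$ gives (1).

Give the pair $(U,s)$ the mass $\gamma(U,s)^2/|\Aut(U,s)|$. In rank $1$, the total mass is $1$. If $h^0(U/s)=r$, then $\partial=0$ for a proportion $q^{-r}$ of the extensions. So when the rank increases by one, the mass at $h^0=r$ stays at $r$ with weight $q^{-r}$ and moves to $r+1$ with weight $1-q^{-r}$. This is a Markov chain in which $r\to\infty$, and the mean of $q^r-1$ is multiplied by $q$ at each step. The sums in (2) and (3) for rank $k\geq1$ are the means of $q^r-1$ and $1-q^{-r}$. Both claims follow.

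Two sections of a unipotent bundle span the same line over $D$ only if they differ by a factor in $\FF_q^\times$, on which $\omega$ is trivial. So the squared norm in (4) is $q-1$ times the total mass of the pairs.
\end{proof}

\begin{pg}
Let $\Phi\in\cH$ have degree $m$. By Macdonald's formula for the Satake transform \cite[V.3]{Ma}, there is a function $\cL_\Phi$ on torsion sheaves of degree $m$, \emph{independent of $k$}, such that summing over $E\supset E'$ with weight $q^{-m(k-1)/2}\cL_\Phi(E/E')$ is the Hecke operator $\Phi$ in rank $k$. Define
$$ P_\Phi(E)=q^{-m(k-1)/2}\sum_{E'\subset E}\cL_\Phi(E/E')\,\Gamma(E'),\qquad k=\rk E. $$
In each rank, $P_\Phi$ is supported on finitely many bundles, of degree $m$ and without negative slopes. If $\varphi$ is an eigenfunction with parameter $\sigma$, then
\begin{equation}\label{pairing}
\sum_EP_\Phi(E)\varphi(E)/|\Aut E|=(-1)^k\,\Phi(\sigma)\,W_\varphi(1).
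\end{equation}
\end{pg}

\begin{lemma}\label{split}
If $V>0$ and $U$ is semistable of degree $0$, then
$$ \frac{P_\Phi(V\oplus U)}{|\Aut(V\oplus U)|^{1/2}}=\frac{P_\Phi(V)}{|\Aut V|^{1/2}}\cdot\Gamma^\circ(U),\qquad\text{where}\quad\Gamma^\circ(U)=\frac{\Gamma(U)}{|\Aut U|^{1/2}}. $$
\end{lemma}

\begin{proof}
A unipotent $E'\subset V\oplus U$ of full rank surjects onto $U$, since both are semistable of degree $0$. So we can assume that $U$ is unipotent, and $U'=E'\cap V$ is unipotent too. For given $U'$, the sheaves $E'$ correspond to the $q^{m\rk U}$ elements of $\Hom(U,V/U')$. This group surjects onto $\Ext^1(U,U')$, which surjects onto $\Hom(H^0(U),H^1(U'))$. Hence $h^0(E')=r+e$, where $r=h^0(U')$ and $e$ is the dimension of the kernel of a uniformly random linear map $H^0(U)\to\FF_q^r$.

Choose the images of a basis one at a time. If the kernel has dimension $e$ after $i$ steps, it grows in the next step with probability $q^{i-e-r}$. In that case $(q)_{r+e}$ is multiplied by $1-q^{r+e+1}$. So the expected factor is $1-q^{i+1}$, and the mean of $\Gamma(E')$ is $\Gamma(U')\Gamma(U)$. This gives $P_\Phi(V\oplus U)=q^{m\rk U/2}P_\Phi(V)\Gamma(U)$. Finally, $|\Aut(V\oplus U)|=q^{m\rk U}|\Aut V||\Aut U|$.
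\end{proof}

\section{Unitary integrals}\label{s3}

\noindent
The three results of this section concern integrals over unitary groups. Their proofs deform the curve by a complex parameter $t$; later sections use only $t=1$.

\begin{pg}
In this section, put $v_m=(1-(t/\alpha)^m)(1-(t/\bar\alpha)^m)$. Choose $\epsilon>0$ and a convex open neighbourhood $\cU$ of $[0,1]$ on which $|t|<q^{1/4}$ and $\operatorname{Re}v_m\geq\epsilon$ for all $m$. Fix $d$, and put $a=(t/\alpha)^d$, $b=(t/\bar\alpha)^d$ and $\tau=t^dq^{-d/2}$, so that $\tau^2=ab$. All Haar measures have mass $1$. For $\Theta\in\Un(N)$, define
\begin{align*}
M(\Theta)&=\exp\sum_{j\geq1}\Bigl(1-\frac1{v_{dj}}\Bigr)\frac{|\tr\Theta^j|^2}j,\qquad\qquad I=\int_{\Un(N)}M(\Theta)\,d\Theta,\\
J_l(P)&=\int_{\Un(l)}P(y)\,\exp\Bigl(\sum_{j\geq1}(1-v_{dj})\frac{|\tr y^j|^2}j\Bigr)\,dy,\\
Z_l(\Theta)&=\tau^{2Nl}J_l\bigl(\det(1-\tau\Theta\otimes y)^{-1}\det(1-\tau\Theta^{-1}\otimes y^{-1})^{-1}\bigr),
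\end{align*}
as well as $Z=\sum_{l\geq0}Z_l$ and $B(T)=\prod_{i\geq1}(1-a^iT)^{-1}(1-b^iT)^{-1}$. We add an index $d$ when $d$ varies.
\end{pg}

\begin{lemma}\label{bounds}
\begin{enumerate}
\item We have $Z_l=O(|\tau|^{2Nl})$, uniformly in $d$, $l$, $\Theta$ and $t\in\cU$.
\item Let $P$ be a monomial of weight at most $m$ both in the $\tr y^j$ and in their conjugates. Let $J_\infty(P)$ be $B(1)$ times the mean of $P$ for independent Gaussians $\tr y^j$ of variance $j/v_{dj}$. There is a $\vartheta<1$, depending only on $X$, such that for $t=1$,
$$ |J_\infty(P)|\leq(m+2)^{C(m+1)},\quad |J_l(P)-J_\infty(P)|\leq(m+2)^{C(m+1)}\vartheta^{\,d\max(0,\,l+1-m)}. $$
\end{enumerate}
\end{lemma}

\begin{proof}
Expand products of traces in Schur functions. This shows that their Haar moments of weight at most $l$ are those of independent Gaussians of variance $j$, and that the mean of $\prod|\tr y^j|^{2k_j}$ never exceeds the Gaussian one (cf.\ \cite{DE}). So the mean of $\exp\sum\gamma_j|\tr y^j|^2/j$ is at most $\prod(1-\gamma_j)^{-1}$ if $0\leq\gamma_j<1$.

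Take $\gamma_j=\max(0,1-\operatorname{Re}v_{dj})+\epsilon/2j^2$. The second summand absorbs the determinants at the cost of a constant, and it absorbs $P$ at the cost of $(m+2)^{Cm}$. This proves (1) and bounds $J_l(P)$ on $\cU$. The same bound holds for the corresponding Gaussian integral, which equals $J_\infty(P)$. Since $1-v_{dj}=O(t^{dj})$, the difference vanishes at $t=0$ to order at least $d(l+1-m)$. Map $\cU$ conformally to a disc and apply the Schwarz lemma.
\end{proof}

\begin{prop}\label{identity}
For $t\in\cU$, we have $\int_{\Un(N)}M(\Theta)Z(\Theta)\,d\Theta=B(1)^{-1}$.
\end{prop}

\begin{proof}
Both sides are holomorphic, so it suffices to compare Taylor series at $t=0$. Write $p_j=\tr\Theta^j$, and let $\langle\ \rangle$ be the mean for independent Gaussians $p_j$ of variance $j$. Expand the Fredholm determinant in the formula of Geronimo--Case and Borodin--Okounkov (\cite{GC}, \cite{BO}) and compare coefficients of the symbol, as in \cite{Mu}. For a polynomial $Q$, this gives the finite sum
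$$ \int Q(p_j,\bar p_j)\,d\Theta=\sum_{k\geq0}\frac1{k!^2}\oint\prod_{i=1}^k\Bigl(\frac{z_i}{w_i}\Bigr)^N\frac{\prod_{i\neq j}(1-\frac{z_i}{z_j})(1-\frac{w_i}{w_j})}{\prod_{i,j}(1-\frac{z_i}{w_j})(1-\frac{w_j}{z_i})}\,\bigl\langle Q(p_j+A_j,\bar p_j-A_{-j})\bigr\rangle . $$
Here $A_j=\sum_i(z_i^j-w_i^j)$, and $\oint$ is the mean over circles $|z_i|=r<1$ and $|w_i|=1$.

Apply this to the Taylor coefficients of $M\exp\sum(p_jY_j+\bar p_jY_{-j})/j$, where $Y_j=\tau^{|j|}\tr y^j$. The Gaussian mean is
$$ \prod_jv_{dj}\cdot\exp\sum_j\frac{(1-v_{dj})A_jA_{-j}+v_{dj}(A_jY_j-A_{-j}Y_{-j}+Y_jY_{-j})}j, $$
and $\prod_jv_{dj}=B(1)^{-1}$. Put $c=(1-\tau^2)/v_d$ and
$$ \zeta(u)=\frac{(1-au)(1-bu)}{(1-u)(1-\tau^2u)},\qquad G_k=c^{2k}\prod_i\Bigl(\frac{z_i}{w_i}\Bigr)^N\frac{\prod_{i,j}\zeta(z_i/w_j)\zeta(w_j/z_i)}{\prod_{i\neq j}\zeta(z_i/z_j)\zeta(w_i/w_j)} . $$
Note that $\zeta(u)=\exp\sum v_{dj}u^j/j=\zeta(1/\tau^2u)$. By Weyl's integration formula, $B(1)\int MZ=\sum_{k,l}S_{k,l}$ as power series, where
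$$ S_{k,l}=\frac{\tau^{2Nl}c^l}{k!^2\,l!}\oint G_k\cdot\frac{\prod_{i,j}\zeta(\tau^2y_i/y_j)}{\prod_{i\neq j}\zeta(y_i/y_j)}\prod_{i,j}\frac{\zeta(\tau y_iz_j)\,\zeta(\tau/y_iw_j)}{\zeta(\tau y_iw_j)\,\zeta(\tau/y_iz_j)} $$
and $|y_1|=\dots=|y_l|=1$. Since $S_{0,0}=1$, it remains to show that $\sum_{k+l=e}S_{k,l}=0$ for $e\geq1$ and small $t\neq0$.

The mean of $G_e$ over circles $|z_i|=r'$ slightly inside $|\tau|^2$ is zero, because we can let $r'$ tend to $0$. Move the $z_i$ across $|z_i|=|\tau|^2$ one at a time. The only poles that we meet are $z_i=\tau^2w_j$, where $\zeta(w_j/z_i)/z_i$ has residue $-1/c$. So the pair $(z_i,w_j)$ leaves the factor $\tau^{2N}c\,\zeta(\tau^2)$. By the functional equation of $\zeta$, its interactions with another $z$ and another $w$ become
$$ \zeta(z/w_j)/\zeta(\tau^2w_j/z)\qquad\text{and}\qquad\zeta(\tau^2w_j/w)/\zeta(w/w_j). $$
In particular, $w_j$ cannot be used twice. No pole prevents us from moving the remaining $z$ to the radius $r$, and then the used $w_j$ to the radius $1/|\tau|$. Substituting $w_j=1/\tau y_j$ gives the integrand of $S_{k,l}$. There are $\binom el^2l!=e!^2/k!^2l!$ ways to form $l$ pairs, which proves the claim.
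\end{proof}

\begin{pg}
For a homogeneous symmetric Laurent polynomial $f$ on $\Un(N)$, define
$$ A_f(\Theta;T)=(1-T)\sum_{j\in\ZZ}T^j\int\exp\Bigl(\sum_i\frac{\tr\Theta^i\,\overline{\tr\Theta'^i}}{iv_{di}}\Bigr)\Bigl(\frac{\det\Theta'}{\det\Theta}\Bigr)^jf(\Theta')M(\Theta')\,d\Theta' . $$
The exponential is to be expanded into homogeneous components, of which at most one contributes for each $j$. Put $T_0=q^{1/20}$.
\end{pg}

\begin{lemma}\label{local}
Let $t=1$. The series $A_f(\Theta;T^d)$ converges for $0<|T|\leq T_0$ and is bounded on $|T|=T_0$, uniformly in $\Theta$. For $f=|\tr\Theta^j|^2$, the bound is $C^{dj}$. Moreover, $A_f(\Theta;1)=f(\Theta)$, and for $|T|\leq T_0$,
$$ A_1(\Theta;T^d)=I\,B(T^d)\,\bigl(1+O(q^{-6d/5})\bigr). $$
\end{lemma}

\begin{proof}
Let $t$ vary again. Put $\beta_i=v_{di}^{-1}-1$ and
$$ g(\Theta')=\exp\sum_i\beta_i\,(\tr\Theta^i-\tr\Theta'^i)\,\overline{\tr\Theta'^i}/i . $$
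Let $[\ ]_k$ be the projection onto the characters whose highest weight has last entry $-k$. Cauchy's identity gives $A_f(\Theta;T)=\sum_kT^k[fg]_k(\Theta)$.

The function $g$ is holomorphic in $t^d$ and uniformly bounded for $|t|\leq q^{9/20}$. Its coefficient of $t^{de}$ is thus $O(q^{-9de/20})$. This coefficient has weight at most $e$ both in $\Theta'$ and in $\Theta'^{-1}$. It therefore involves only $k\leq e$, and only polynomially many characters of polynomial dimension. So it contributes $O((e+1)^Cq^{-2de/5})$ to $A_1(\Theta;T^d)$. The same argument bounds $A_f$. Since $g(\Theta)=1$, we get $A_f(\Theta;1)=f(\Theta)$.

The Taylor coefficients of $I\,B(T^d)$ satisfy the same estimate. So it remains to prove that $A_1(\Theta;T)\equiv I\,B(T)$ modulo $t^{3d}$. Modulo $t^{3d}$, both sides are quadratic in $T$. The constant terms agree, because $g$ has no component of positive degree and its component of degree $0$ is $M$. The values at $T=1$ agree by Proposition \ref{identity}, because $Z\equiv1$ modulo $t^{2Nd}$.

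Write $x=\tr\Theta$, $y=\tr\Theta^2$ and $S=(x^2+y)/2$, with primes for $\Theta'$. By Cauchy's identity, the only term of $g$ that contributes to $[g]_2$ modulo $t^{3d}$ is
$$ \tfrac12\bigl(\beta_1^2(x-x')^2+\beta_2(y-y')\bigr)\bar S' . $$
For $N\geq2$, Pieri's rule gives
$$ [\bar S]_2=\bar S,\quad[x\bar S]_2=x\bar S-\bar x,\quad[x^2\bar S]_2=x^2\bar S-2|x|^2+1,\quad[y\bar S]_2=y\bar S-1 . $$
Hence $[g]_2(\Theta)\equiv(\beta_1^2+\beta_2)/2\equiv a^2+ab+b^2$. This is the coefficient of $T^2$ in $I\,B(T)$.
\end{proof}

\section{The Whittaker measure}\label{s4}

\noindent
We now decompose the functional $W_\varphi(1)$ spectrally. The integrals of the previous section appear as the contribution of the Eisenstein series.

\begin{pg}\label{whittaker}
We use the spectral decomposition of $L_n$ and $L_n^0$ (\cite{MW1}, \cite{MW2}). Representations induced from residual ones are not generic. So $W_\varphi(1)$ is carried by the isobaric sums $\Pi$ of unitary cuspidal representations. Such a $\Pi$ in $L_n$ has conductor exactly $D$, since $\omega$ has. It therefore contributes only its newvector $\varphi_\Pi$ (\cite{JPSS}). Multiplying the Plancherel measure by $|W_{\varphi_\Pi}(1)|^2$ defines measures, which we denote by $(q-1)\nu_n$ for $L_n$ and by $\nu^0_n$ for $L_n^0$. By Lemma \ref{gamma}, $\nu_n$ has mass $1$. Let $\nu_n'$ be its restriction to the primitive $\Pi$, considered as an invariant measure on $\cT$.

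Recall Shintani's formula $W_\varphi(\varpi^\lambda)=\delta^{1/2}(\varpi^\lambda)s_\lambda(z)W_\varphi(1)$, where $z$ is the parameter of $\Pi$ and $\delta$ is the modulus character. At the places of $D$, it remains true for diagonal matrices with last entry $1$ (\cite{Mi}).
\end{pg}

\begin{lemma}\label{cuspweight}
Let $\pi$ be cuspidal with parameter $z$. The circle of twists $\pi\otimes u^{\deg}$ has mass
$$ \frac{q^m-1}{K_m(z,z)}\ \text{ for }\nu_n^0,\qquad\text{and}\qquad\frac{|\cO_D^\times|\,q^{m-nN}}{(q-1)K_m(z,z)}\ \text{ for }\nu_n, $$
where $m$ is any sufficiently large multiple of $n$.
\end{lemma}

\begin{proof}
The functional $W_\varphi(1)$ involves only bundles of degree $0$, on which all twists agree. Up to the factor $q-1$, the mass is thus $|W_\varphi(1)|^2/\|\varphi\|^2$, with the norm taken in degree $0$, or equivalently in degree $m$. Rankin--Selberg unfolding shows that $K_m(z,z)|W_\varphi(1)|^2$ is the integral in degree $m$ of $|\varphi(E,\ell)|^2$ times the number of sections $s\neq0$ of $E$ that generate $\ell$. Since $\varphi$ has finite support modulo the centre, this number is $q^m-1$ or $|\cO_D^\times|q^{m-nN}$, respectively, for large $m$.
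\end{proof}

\begin{prop}\label{eisenstein}
\begin{enumerate}
\item The measure $\nu^0_k$ is the sum, over all $(l_\xi)$ with $\sum dl_\xi=k$, of the products of the measures $J_{d,l_\xi}$. Here the eigenvalues of $y\in\Un(l_\xi)$ are the numbers $u^d$ for the constituents $\sigma_\xi\otimes u^{\deg}$.
\item Put $Z^{(k)}(z)=\sum_{\sum dl_\xi=k}\prod_\xi Z_{d,l_\xi}(\Theta_\xi)$. Then
$$ \sum_{k=0}^{n-1}\int_\cT Z^{(k)}\,d\nu'_{n-k}=1\qquad\text{and}\qquad\sum_{k\geq0}\sup Z^{(k)}<\infty . $$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Pi$ be induced from $\sigma\otimes\Pi'$ on the lower parabolic $Q$ of type $(k,n-k)$, with $\sigma$ unramified and $\Pi'$ primitive. Since $\AA/F$ has volume $1$, Eisenstein series preserve norms if all maximal compact subgroups are given volume $1$. The newvector is supported on $Q(\AA)K_0(D)$, with value $\varphi_\sigma\otimes\varphi_{\Pi'}$ at $1$. Its squared norm is the proportion $\rho$ of primitive rows modulo $D$ whose last $n-k$ entries are primitive. The volume of $K_0(D)$ in rank $n$ is $q^{-Nk}\rho$ times its volume in rank $n-k$.

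The Jacquet integral contributes the factor $L(1,\Pi'\times\sigma^\vee)^{-1}$ to $W_\varphi(1)$. Outside $D$, this is the formula of Casselman and Shalika \cite{CS}. At a place of $D$, write an element of the unipotent radical opposite to $Q$ as $pp_0$, with $p\in Q$ and $p_0$ in the maximal compact subgroup. The lower right block of $p$ has an integral last row. If this row is primitive, we can choose $p$ and $p_0$ in the mirabolic subgroup, and the integrand is given by Shintani's formula. Otherwise the newvector vanishes, and so does Shintani's formula, since the local $L$-factor of $\Pi'$ has fewer than $n-k$ roots. So the integrand is the unramified one with some Satake parameters set to $0$, and the formula persists. Altogether,
\begin{equation}\label{induction}
d\nu_n(\Pi)=q^{-Nk}\,|L(1,\Pi'\times\sigma^\vee)|^{-2}\,d\nu_k^0(\sigma)\,d\nu'_{n-k}(\Pi').
\end{equation}

For $D=0$, the same calculation expresses $\nu_k^0$ as the product of the measures of the cuspidal constituents $\sigma_i$, times $\prod_{i<j}|L(1,\sigma_i\times\sigma_j^\vee)|^{-2}$, divided by $\prod l_\xi!$. This $L$-value is $\zeta(y_i/y_j)$ if $\sigma_i$ and $\sigma_j$ belong to the same $\xi$, and $1$ otherwise. For $\sigma_\xi$, the series \eqref{kernel} is the zeta function of $X\otimes\FF_{q^d}$. By Lemma \ref{cuspweight}, its circle has mass $(q^d-1)/h_d=c$. Now (1) is Weyl's integration formula, because
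$$ c^l\prod_{i\neq j}\zeta(y_i/y_j)^{-1}=\prod_{i\neq j}(1-y_i/y_j)\cdot\exp\sum_j(1-v_{dj})|\tr y^j|^2/j . $$
The equality in (2) follows by integrating \eqref{induction}. By Lemma \ref{bounds}, we have $\sum_l\sup Z_{d,l}=1+O(q^{-dN})$. The product over $\xi$ converges since $N\geq2$.
\end{proof}

\part{Applications to cusp forms}\label{part2}

\section{Newforms as functions on bundles}\label{s5}

\noindent
The values of a newform at suitable bundles are functions of its parameter that do not depend on the rank. In this section we expand polynomials on $\cT$ in terms of these functions and obtain an upper bound for $\nu_n'$.

\begin{pg}
For $z\in\cT$ and a bundle $E$ of degree $m$, define
$$ \Psi_z(E)=\bigl(q^m|\Aut E|\bigr)^{-1/2}\sum_{\deg\lambda=m}s_\lambda(z)\,P_{s_\lambda}(E). $$
\end{pg}

\begin{lemma}\label{cauchy}
There is an $x_0>1$ such that for all $z,z'\in\cT$, with sums over the $V>0$ of degree $m$,
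$$ \sum_V\Psi_z(V)\overline{\Psi_{z'}(V)}=K_m(z,z')\qquad\text{and}\qquad\sum_Vx_0^{\rk V}|\Psi_z(V)|^2\leq(m+2)^{Cm}. $$
\end{lemma}

\begin{proof}
For $\Phi$ of degree $m$, put $S_\Phi(x)=\sum_{V>0}x^{\rk V}|P_\Phi(V)|^2/|\Aut V|$. By \eqref{pairing} and Lemmas \ref{gamma} and \ref{split},
$$ R(x)\,S_\Phi(x)=\sum_kx^k\int|\Phi|^2\,d\nu_k^0 . $$
In the coordinates of Proposition \ref{eisenstein}, we have $p_j(\xi^{-1})=-q^{dj/2}v_{dj}\tr y^j$. Expand $\Phi$ into monomials and divide by the same equation for $\Phi=1$. Then $S_\Phi(x)$ becomes a linear combination of finite products of quotients
$$ (1-x^d)\sum_lx^{dl}J_l(P)\ \Big/\ (1-x^d)\sum_lx^{dl}J_l(1). $$
By Lemma \ref{bounds}, numerator and denominator are holomorphic for $|x|<1/\vartheta$, with values $J_\infty(P)$ and $J_\infty(1)$ at $x=1$. The denominator is positive on $[0,1]$, and it tends to $1$ locally uniformly as $d\to\infty$. So it is bounded below on some interval $[0,x_0]$ with $x_0>1$, uniformly in $d$.

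Since $S_\Phi$ has non-negative coefficients, it converges at $x_0$ by Pringsheim's theorem. At $x=1$, we obtain the mean of $|\Phi|^2$ for independent Gaussians $p_j(\xi)$ of variance $q^{dj}jv_{dj}$. By paragraph \ref{hecke}, this is $q^m\|\Phi\|^2$. Polarisation gives the first claim. The element $\sum s_\lambda(z)s_\lambda$ is a combination of at most $C^m$ monomials with coefficients at most $C^m$. So the second claim follows from Lemma \ref{bounds} by evaluating at $x_0$.
\end{proof}

\begin{lemma}\label{slopes}
The function $\Psi_z$ is supported on bundles with slopes in $[0,N]$. If $V$ has slopes in $(0,N)$, and $U$ and $U'$ are semistable of degree $0$, then
$$ \Psi_z\bigl(U(D)\oplus V\oplus U'\bigr)=\varepsilon(z)^{\rk U}\,\Gamma^\circ(U)\,\Psi_z(V)\,\Gamma^\circ(U'). $$
\end{lemma}

\begin{proof}
We know that $\Psi_z$ vanishes in the presence of a negative slope, and Lemma \ref{split} removes $U'$. The assertions at slope $N$ follow from these once we show that
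\begin{equation}\label{fe}
\Psi_z(E)=\varepsilon(z)^k\,\overline{\Psi_z(E^\vee(D))}\qquad\text{for }\rk E=k .
\end{equation}
Both sides have finite support in degree $m$. So it suffices to sum them against $\varphi(E)|\Aut E|^{-1/2}$ for all eigenfunctions $\varphi$ in the spectrum of $L^0_k$.

Let $\sigma$ be the parameter of $\varphi$ and $\omega_\sigma$ its central character, and put $\beta_m=q^{-m/2}\sum_{\deg\lambda=m}s_\lambda(z)s_\lambda(\sigma)$. The function $E\mapsto\overline{\varphi(E^\vee)}$ has the same parameter and the conjugate first Whittaker coefficient. By \eqref{pairing}, the two sums are $(-1)^kW_\varphi(1)$ times $\beta_m$ and $\varepsilon(z)^k\omega_\sigma(D)\bar\beta_{kN-m}$, respectively.

If $W_\varphi(1)\neq0$, then $\sigma$ is a sum of twists $\sigma_\xi\otimes u^{\deg}$, and $\sum\beta_mT^m$ is the product of the corresponding polynomials $\det(1-(uT)^d\Theta_\xi)$. Its roots lie on the unit circle, so $\beta_m=\beta_{kN}\bar\beta_{kN-m}$. The central character of such a twist has the value $(-1)^{(d-1)N}u^{dN}\xi(D)$ at $D$. Thus \eqref{det} gives $\beta_{kN}=\varepsilon(z)^k\omega_\sigma(D)$, which proves \eqref{fe}.
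\end{proof}

\begin{pg}
We define an invariant probability measure $\mu$ on $\cT$. Let $\det\Theta_1$ be uniformly distributed. Given its value, let the $\Theta_\xi$ be independent, with density proportional to $M_d$ on the coset of $\mathrm{SU}(N)$ prescribed by \eqref{det}. The functions $M_d$ and $Z_d$ are unchanged by scalars. So Propositions \ref{identity} and \ref{eisenstein} give
\begin{equation}\label{kappa}
\kappa:=\prod_\xi\frac1{I_dB_d(1)}=\sum_{k\geq0}\int Z^{(k)}\,d\mu<\infty .
\end{equation}

Let $\cV$ be the set of bundles with slopes in $(0,N)$ and degree divisible by $N$. For $V\in\cV$, the function $e_V(z)=\Psi_z(V)\,\varepsilon(z)^{-\deg V/N}$ is invariant. An \emph{invariant polynomial} is a linear combination of finite products $\prod f_\xi(\Theta_\xi)$, where $f_\xi$ is a symmetric Laurent polynomial, homogeneous of degree $w_\xi$, and $\sum dw_\xi=0$. These are dense in the invariant continuous functions. Put $\hat f(V)=\int f\bar e_V\,d\mu$.
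\end{pg}

\begin{prop}\label{expansion}
Let $f$ be an invariant polynomial. Then $\sum_{V\in\cV}|\hat f(V)|^2=\kappa\int|f|^2d\mu$, and for all $j,k\geq1$,
$$ \sup_\cT\ \Bigl|\,\kappa f-\sum_{\deg V\leq jN,\ \rk V\leq k}\hat f(V)\,e_V\Bigr|\ \leq\ C_f\bigl(T_0^{-j}+(j+2)^{Cj}x_0^{-k}\bigr). $$
For $f=|\tr\Theta_\xi^i|^2$, we can take $C_f=C^{di}$.
\end{prop}

\begin{proof}
Put $H(T)=\sum_{V\in\cV}\hat f(V)e_V(z)T^{\deg V/N}$. Lemmas \ref{cauchy}, \ref{slopes} and \ref{gamma} give
$$ R(T)\,H(T)=\sum_jT^j\int K_{jN}(z,z')\,\bigl(\varepsilon(z')/\varepsilon(z)\bigr)^jf(z')\,d\mu(z'). $$
Let $f=\prod f_\xi$ and insert \eqref{kernel}. Multiplying $\Theta'_\xi$ by $N$-th roots of unity shows that only components of degree $w_\xi+Nj_\xi$ of the factor at $\xi$ contribute, with $j_\xi\in\ZZ$. Then $j=\sum dj_\xi$. By \eqref{det}, the power of $\varepsilon(z')/\varepsilon(z)$ equals $\prod(\det\Theta'_\xi/\det\Theta_\xi)^{j_\xi}$. Each factor of the integrand is now unchanged by scalars and can be integrated over all of $\Un(N)$. So the right hand side is $\prod_\xi A_{f_\xi}(\Theta_\xi;T^d)/I_d(1-T^d)$. On the other hand,
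$$ \prod_\xi\frac{B_d(T^d)}{1-T^d}=\exp\sum_m\frac{h_m(1-q^{-m})}{mv_m}\,T^m=R(T). $$
Therefore
$$ H(T)=\prod_\xi\frac{A_{f_\xi}(\Theta_\xi;T^d)}{I_d\,B_d(T^d)} . $$
There are $O(q^d)$ elements $\xi$ for each $d$. By Lemma \ref{local}, the product converges for $|T|\leq T_0$, uniformly in $z$, and $H(1)=\kappa f(z)$. Cauchy's estimate bounds the terms with $\deg V>jN$, and Lemma \ref{cauchy} bounds the remaining terms with $\rk V>k$. This proves the inequality, which extends to all $f$ by linearity. Integrating against $\bar f$ gives the first claim.
\end{proof}

\begin{prop}\label{bessel}
Uniformly for all complex numbers $\gamma_V$ indexed by the $V\in\cV$ of rank at most $n/4$, we have
$$ \int\Bigl|\sum_V\gamma_Ve_V\Bigr|^2d\nu_n'\leq\bigl(1+o(1)\bigr)\sum_V|\gamma_V|^2\qquad(n\to\infty). $$
\end{prop}

\begin{proof}
Let $\varphi$ be the newvector of a primitive $\Pi$ with parameter $z$. Consider its Fourier expansion on the mirabolic subgroup. A degenerate term comes from a constant term of type $(k,n-k)$ with $k\geq1$. As a function on $\GL_k(\AA)$, this is an unramified automorphic form whose cuspidal support is ramified. So it vanishes, and $\varphi(\operatorname{diag}(g,1))$ is the usual sum of translates of $W_\varphi$. Unfold this sum against the eigenfunctions in rank $n-1$ and compare with \eqref{pairing}. By Shintani's formula, we obtain
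$$ \varphi(E\oplus\cO,\cO_D)=(-1)^{n-1}\,W_\varphi(1)\,|\Aut E|^{1/2}\,\Psi_z(E) $$
for every bundle $E$ of rank $n-1$.

The pairs $(E\oplus\cO,\cO_D)$ are pairwise non-isomorphic. Writing automorphisms as block matrices shows that such a pair has $(q-1)\,|\Aut E|\,q^{r(E)}$ of them, where $r(E)=h^0(E(-D))+h^0(E^\vee)$. Apply Plancherel's formula to a combination of the evaluations at these pairs, and keep only the primitive spectrum. This gives
$$ \int\Bigl|\sum_Ec_E\,q^{-r(E)/2}\Psi_z(E)\Bigr|^2d\nu'_n\leq\sum_E|c_E|^2 . $$
For $V$ as in the statement, put $i=\lfloor n/2\rfloor-\deg V/N$ and $i'=n-1-i-\rk V$. Both are at least $n/4-1$. For unipotent $U$ and $U'$ of ranks $i$ and $i'$, let $E=U(D)\oplus V\oplus U'$. Then $r(E)=h^0(U)+h^0(U')$. Choose
$$ c_E=\gamma_V\,\Gamma^\circ(U)\,\Gamma^\circ(U')\,q^{-r(E)/2}/\eta_i\eta_{i'} . $$
By Lemma \ref{slopes}, the inner sum is $\varepsilon^{\lfloor n/2\rfloor}\sum\gamma_Ve_V$. The right hand side is $\sum|\gamma_V|^2/\eta_i\eta_{i'}$, and $\eta_i\to1$ by Lemma \ref{gamma}.
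\end{proof}

\begin{cor}\label{upper}
For every $A>0$, uniformly in the invariant polynomial $f$,
$$ \|f\|_{L^2(\nu'_n)}\leq\bigl(\kappa^{-1/2}+o(1)\bigr)\|f\|_{L^2(\mu)}+O_A(C_f\,n^{-A}). $$
\end{cor}

\begin{proof}
Combine Propositions \ref{expansion} and \ref{bessel}, with $k=\lfloor n/4\rfloor$ and $j$ a large multiple of $\log n$.
\end{proof}

\section{The weighted limit}\label{s6}

\noindent
We show that the upper bound is attained, and that it is attained by the cusp forms alone.

\begin{thm}\label{weighted}
Both $\nu_n'$ and its cuspidal part converge weakly to $\kappa^{-1}\mu$.
\end{thm}

\begin{proof}
Every non-negative invariant continuous function is a uniform limit of functions $|f|^2$. By Corollary \ref{upper}, every weak limit point of the $\nu'_n$ is at most $\kappa^{-1}\mu$. In particular, for each $k$,
$$ \limsup_n\int Z^{(k)}\,d\nu'_{n-k}\leq\kappa^{-1}\int Z^{(k)}\,d\mu . $$
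By \eqref{kappa}, the right hand sides add up to $1$. By Proposition \ref{eisenstein}, the integrals on the left add up to $1$ for every $n$, and they are dominated by a convergent series. Since $Z^{(0)}=1$, it follows that $\liminf\nu_n'(\cT)\geq\kappa^{-1}$. Hence $\nu'_n\to\kappa^{-1}\mu$.

A primitive $\Pi$ that is not cuspidal has a constituent whose conductor $D_1$ has degree $N_1$ with $0<N_1<N$. Fix $\xi\neq1$ and apply \eqref{det} to this constituent. It says that a product of $N_1$ eigenvalues of $\Theta_\xi$ equals $\xi(D_1)$ times the $d$-th power of a product of $N_1$ eigenvalues of $\Theta_1$. These finitely many conditions define a closed $\mu$-null set, whose mass under $\nu'_n$ therefore tends to $0$.
\end{proof}

\section{The space of cusp forms}\label{s7}

\noindent
It remains to remove the weights. They are inverse residues of Rankin--Selberg series, which we approximate by continuous functions on $\cT$.

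\begin{pg}\label{residue}
For $z\in\cT$, put
$$ \varrho_m=q^{-m}\sum_{y\in X(\FF_{q^m})}|a_m(y)(z)|^2=h_m^{-1}\sum_{\xi:\,d\mid m}d\,\bigl|\tr\Theta_\xi^{m/d}\bigr|^2 . $$
Then $0\leq\varrho_m\leq N^2$, and $\sum K_m(z,z)T^m=\exp\sum\varrho_m(qT)^m/m$.

Let $z$ be the parameter of $\pi\in\cA_n$. The local system of $\pi$ has $e$ distinct geometric constituents, which Frobenius permutes cyclically. Here $e$ is the number of twists $u^{\deg}$ that fix $\pi$. Each constituent is ramified, so $e\leq N$. The cohomology of the endomorphism sheaf on $X-D$ has dimension $O(n^2)$. By \cite{La} and \cite{De2}, $\varrho_m$ equals $e$ if $e\mid m$ and $0$ otherwise, up to $O(n^2q^{-m/2})$. Hence
$$ \Lambda_k=\exp\sum_{m\leq k}(\varrho_m-1)/m $$
has a limit $\Lambda$ as $k\to\infty$, and $\Lambda=(1+o(1))\Lambda_{k_n}$ uniformly in $\pi$, where $k_n=\lfloor6\log_qn\rfloor$. Moreover, $K_m(z,z)\sim e\Lambda q^m$ along the multiples of $e$.

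The circle of $\pi$ contains $n/e$ elements of $\cA_n$. By Lemma \ref{cuspweight}, we have for every invariant function $f$ that
\begin{equation}\label{count}
\sum_{\pi\in\cA_n}f(\pi)=\frac{(q-1)\,n\,q^{nN}}{|\cO_D^\times|}\int_{\rm cusp}f\,\Lambda\;d\nu_n' .
\end{equation}
\end{pg}

\begin{lemma}\label{tail}
The functions $\Lambda_k$ converge in $L^1(\mu)$ to an almost everywhere positive function $\Lambda$, and
$$ \lim_{k\to\infty}\ \limsup_{n\to\infty}\int_{\rm cusp}|\Lambda-\Lambda_k|\,d\nu_n'=0 . $$
\end{lemma}

\begin{proof}
The terms of $\varrho_m$ with $d<m$ add up to $O(q^{-m/2})$. For $d=m$, the variables $|\tr\Theta_\xi|^2$ are bounded and independent under $\mu$, with mean $1+O(q^{-m/2})$. Thus $\int(\varrho_m-1)^2d\mu=O(mq^{-m})$. For $f=\varrho_m-1$, we have $C_f\leq C^m$. By Corollary \ref{upper}, the same estimate holds for $\nu'_n$, uniformly for $m\leq k_n$.

Let $m^*$ be the largest $m\leq k_n$ with $|\varrho_m-1|>q^{-m/4}$, or $1$ if there is none. By Chebyshev's inequality, the set where $m^*=m$ has mass $O(mq^{-m/2})$. On this set, $\Lambda$ and all $\Lambda_k$ with $k\leq k_n$ are $O(m^{N^2})$. Where $m^*\leq k$, we have $\Lambda/\Lambda_k=1+O(q^{-k/4})+o(1)$. Summing over $m$ proves the second claim. The same argument without the restriction $m\leq k_n$ proves the first.
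\end{proof}

\begin{thm}\label{main}
Let $X$ be an elliptic curve over $\FF_q$, and let $\omega$ have conductor $D$ of degree $N\geq2$. Let $n$ tend to infinity.
\begin{enumerate}
\item There is a constant $c(X,N)>0$ such that $\#\cA_n\sim c(X,N)\,n\,q^{nN}/|\cO_D^\times|$.
\item The families $(\Theta_\xi(\pi))_{\xi\in\Xi}$ for $\pi\in\cA_n$ equidistribute in $\cT$ with respect to the following law. The determinant of $\Theta_1$ is uniform. Given its value, the $\Theta_\xi$ are independent, and the eigenvalues $u_1,\dotsc,u_N$ of $\Theta_\xi$, subject to \eqref{det}, have density proportional to
$$ \prod_{i<j}\bigl|\theta(u_i/u_j;\alpha^{-d})\bigr|^2 . $$
\end{enumerate}
\end{thm}

\begin{proof}
Let $f$ be an invariant polynomial. By Theorem \ref{weighted} and Lemma \ref{tail}, the integral in \eqref{count} tends to $\kappa^{-1}\int f\Lambda\,d\mu$. For $f=1$, this limit is positive. It does not depend on the choice of $D$, since $\Lambda_k$ is unchanged when the $\Theta_\xi$ are multiplied by scalars. This proves (1).

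The set $\cA_n$ is stable under twists by $n$-th roots of unity. So a polynomial of non-zero weight for the circle action has sum $0$ over $\cA_n$ for large $n$. Hence the limit law exists and is proportional to $\Lambda\mu$.

Each $\Lambda_k$ is a product of functions of the single $\Theta_\xi$. Therefore the conditional independence is preserved, and the density $M_d$ is multiplied by $\exp\sum_j|\tr\Theta_\xi^j|^2/jh_{dj}$. Put $a=\alpha^{-d}$. Then
$$ 1-\frac1{v_{dj}}+\frac1{h_{dj}}=-\sum_{k\geq1}\bigl(a^{kj}+\bar a^{kj}\bigr). $$
So the new density with respect to the Haar measure is $\prod_{i,j}\prod_{k\geq1}(1-a^ku_i/u_j)(1-\bar a^ku_i/u_j)$. Multiplying by Weyl's factor $\prod_{i<j}|1-u_i/u_j|^2$ gives (2).
\end{proof}

\begin{cor}
Let $s\in\CC$, and let $\sigma$ be an unramified cuspidal representation. The proportion of $\pi\in\cA_n$ for which $L(s,\pi\times\sigma)=0$, or for which $L(\,\cdot\,,\pi\times\sigma)$ has a multiple zero, tends to $0$. In particular, $L(\frac12,\pi)L(\frac12,\pi\otimes\chi)\neq0$ for almost all $\pi$, where $\chi$ is the character of the quadratic constant field extension.
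\end{cor}

\begin{proof}
Each exceptional condition defines a closed null set for the limit law.
\end{proof}

\begin{cor}
Any finitely many normalised Hecke eigenvalues $\Phi(\pi)$ with $\Phi\in\cH$ have a joint limit distribution, and it has compact support.
\end{cor}

\begin{proof}
By paragraph \ref{hecke}, each $\Phi$ is a polynomial in the traces $\tr\Theta_\xi^j$.
\end{proof}

\begin{eg}
Let $D$ be a place of degree $2$ and $\omega$ a non-trivial character of $\FF_{q^2}^\times/\FF_q^\times$. Write $a_\pi(x)$ for the normalised Hecke eigenvalue at $x\in X(\FF_q)$, so that $\sum_xa_\pi(x)=-q^{1/2}(u_1+u_2)$. By Jacobi's triple product, $\theta(u;a)$ is proportional to $\sum_{k\in\ZZ}(-1)^ka^{k(k-1)/2}u^k$. Theorem \ref{main} gives
$$ \lim_{n\to\infty}\frac1{\#\cA_n}\sum_{\pi\in\cA_n}\Bigl|\sum_{x\in X(\FF_q)}a_\pi(x)\Bigr|^2=2q\left(1-\frac{\sum_{k\in\ZZ}\alpha^{-k(k-1)/2}\,\bar\alpha^{-k(k+1)/2}}{\sum_{k\in\ZZ}q^{-k(k-1)/2}}\right). $$
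The Haar measure would give the value $q$.
\end{eg}

\end{document}
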